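\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}

\title[Half space Liouville theorems for all exponents]{Half space Liouville theorems for polyharmonic and fractional Lane--Emden equations with arbitrary exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35B53; Secondary 35J40, 35J08, 35R11}

\begin{document}

\begin{abstract}
The equation $(-\Delta)^m u=u^p$ under Dirichlet boundary conditions in a half space is shown to have no positive solution that is bounded on strips. This holds for every order, every dimension and every $p>1$, and also for the fractional Laplacian. For the Laplacian the result is known and rests on a convexity property, whose proof does not carry over to other orders. We use instead an estimate from below for the regular part of Boggio's Green function. The same estimate shows that the second order equation has no positive solution in any coercive epigraph, whatever its growth.
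\end{abstract}

\maketitle

\section{Introduction}

Rescaling large solutions of a semilinear elliptic problem near the boundary leads to a problem in the half space $\HH:=\{x=(x',x_n)\in\R^n:\ x_n>0\}$. For the Lane--Emden equation this limit problem reads
\begin{equation}\label{eq:LE}
(-\Delta)^m u=u^p\ \text{ in }\HH,\qquad u=\partial_nu=\dots=\partial_n^{m-1}u=0\ \text{ on }\partial\HH .
\end{equation}
In the whole space, bounded positive solutions exist as soon as $n>2m$ and $p\ge\frac{n+2m}{n-2m}$. In the half space one expects none, for any $p>1$.

For $m=1$ this was confirmed in several steps. Gidas and Spruck \cite{GS} treated $p\le\frac{n+2}{n-2}$. Dancer \cite{Dancer} showed that bounded solutions increase in $x_n$. He then passed to the limit $x_n\to\infty$ and so reached $p<\frac{n+1}{n-3}$. Farina \cite{Farina} used the stability of that limit to reach the Joseph--Lundgren exponent of $\R^{n-1}$. Chen, Lin and Zou \cite{CLZ} finally excluded bounded solutions for all $p>1$. Dupaigne, Sirakov and Souplet \cite{DSS} extended this to solutions that are monotone or bounded on strips, and to convex nonlinearities. For systems, which include the biharmonic equation under Navier conditions, see \cite{CLZ,LS}.

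Much less is known for other orders. For $m\ge2$, Reichel and Weth \cite{RW1,RW2} excluded bounded solutions of \eqref{eq:LE} up to the exponent $\frac{n+2m}{n-2m}$. Fang and Chen \cite{FC} weakened the boundedness assumption in a part of this range. For $(-\Delta)^s$ with $0<s<1$, Fall and Weth \cite{FW} and Quaas and Xia \cite{QX} excluded bounded solutions for $p<\frac{n-1+2s}{n-1-2s}$; see also \cite{BDGQ,CFY}. The recent polyharmonic Liouville theorems in \cite{Le,WXY} concern the whole space. To our knowledge, the question for all $p>1$ has remained open both for $m\ge2$ and for $0<s<1$.

There are two obstacles. First, in high dimensions and for large $p$ the limit as $x_n\to\infty$ cannot be ruled out on its own, because stable entire solutions exist. Second, the proofs in \cite{CLZ,DSS} show that $\partial_n^2u\ge0$, starting from the fact that $\partial_n^2u$ vanishes on $\partial\HH$. For $m\ge2$ this derivative does not satisfy the boundary conditions. For $s<1$ the solution behaves like the concave function $x_n^s$ near $\partial\HH$.

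We answer the question for the following class of nonlinearities, which is assumed throughout:
\begin{equation}\label{eq:F}
\begin{gathered}
f\in C^1([0,\infty)),\qquad f>0\text{ on }(0,\infty),\\
t\mapsto t^{-p}f(t)\text{ is nondecreasing on $(0,\infty)$ for some }p>1 .
\end{gathered}
\end{equation}
A function is called \emph{bounded on strips} if it is bounded on $\Sigma_\lambda:=\{0<x_n<\lambda\}$ for each $\lambda>0$. It is called \emph{monotone} if it is nondecreasing in $x_n$. Our main result is the following.

\begin{theorem}\label{thm:poly}
Let $m,n\ge1$ be integers and let $u\in C^{2m}(\overline\HH)$ solve
\begin{equation}\label{eq:poly}
(-\Delta)^m u=f(|u|)\ \text{ in }\HH,\qquad u=\partial_nu=\dots=\partial_n^{m-1}u=0\ \text{ on }\partial\HH .
\end{equation}
If $u$ is bounded on strips or monotone, then $u\equiv0$.
\end{theorem}

In particular \eqref{eq:LE} has no bounded positive solution for any $p>1$. Since $f$ need not be convex, the theorem contains cases not covered by \cite{DSS} even for $m=1$. The fractional counterpart reads as follows.

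\begin{theorem}\label{thm:frac}
Let $0<s<1$ and $n\ge1$. Let $u\in C(\R^n)$ be nonnegative with $\int_{\R^n}u(x)(1+|x|)^{-n-2s}\,dx<\infty$, and assume that
\[
(-\Delta)^su=f(u)\ \text{ in }\mathcal D'(\HH),\qquad u=0\ \text{ in }\R^n\setminus\HH .
\]
If $u$ is bounded on strips or monotone, then $u\equiv0$.
\end{theorem}

Both theorems follow from a result on an integral equation, Theorem~\ref{thm:int}, which holds for every real order $s>0$. We do not treat solutions that are neither monotone nor bounded on strips. As far as we know, that case is open for supercritical $p$ even for the Laplacian.

The approach has points in common with the work of Grunau, Robert and Sweers \cite{GRS}, who estimate the biharmonic Green function from below in the absence of a maximum principle. They separate the pairs $x,y$ that are close compared with their distance to the boundary from the remaining pairs. For the latter they rescale to the half space, identify the limit by a uniqueness lemma under a growth condition, and read off a lower bound from Boggio's formula. Our proof also involves such a division and Boggio's formula, but we estimate the \emph{regular part} of the Green function from below. The new point is that the contribution of the close pairs can be absorbed, because linearising the equation gains a factor $p>1$. The outcome is our main estimate, Proposition~\ref{prop:gap}: an entire supersolution that lies above a subsolution of the half space problem exceeds it by a universal factor. Hence it cannot be the limit of that subsolution as $x_n\to\infty$.

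Since only a subsolution is needed, the boundary does not have to be flat when $m=1$.

\begin{theorem}\label{thm:epi}
Let $n\ge2$, let $\varphi\in C(\R^{n-1})$ be bounded from below and let $\Omega=\{x_n>\varphi(x')\}$. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be nonnegative and solve $-\Delta u=f(u)$ in $\Omega$, $u=0$ on $\partial\Omega$. If $u$ is monotone, or if $\varphi(x')\to\infty$ as $|x'|\to\infty$, then $u\equiv0$.
\end{theorem}

No growth condition is imposed here. Nonexistence in coercive epigraphs goes back to Esteban and Lions \cite{EL}, for decaying solutions. Without decay it was known below the Joseph--Lundgren exponents \cite{Farina}. For cones we refer to \cite{DFP}.

Finally, Theorem~\ref{thm:poly} has a consequence in bounded domains, where the Green function may change sign. For any exponent, no blow-up profile can stay attached to the boundary. We write $d(x)$ for the distance of $x$ to $\partial\Omega$.

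\begin{theorem}\label{thm:dom}
Let $\Omega\subset\R^n$ be a bounded $C^{2m,\gamma}$-smooth domain, $0<\gamma<1$, and let $p>1$ and $\varepsilon,L>0$. There is $M_0>0$ with the following property. If $u\in C^{2m}(\overline\Omega)$ solves $(-\Delta)^mu=|u|^p$ under homogeneous Dirichlet conditions and $M:=\|u\|_\infty\ge M_0$, then
\[
|u(x)|\le\varepsilon M\quad\text{whenever}\quad d(x)\le L\,M^{-\frac{p-1}{2m}} .
\]
\end{theorem}

\section{Some auxiliary results for Boggio's kernel}\label{sect:kernel}

We fix $n\ge1$ and a real number $s>0$. For $a>0$ and $0<b\le\infty$ let
\[
\Phi(a,b):=k\int_0^b\frac{\tau^{s-1}}{(a+\tau)^{n/2}}\,d\tau,\qquad k:=\frac{\Gamma(n/2)}{4^s\pi^{n/2}\,\Gamma(s)^2}.
\]
For finite $b$ this function is strictly decreasing in $a$, strictly increasing in $b$, and homogeneous of degree $s-n/2$. The Dirichlet Green functions of $(-\Delta)^s$ in $\HH$ and in a ball $B=B_R(z)$ are
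\begin{align}
G(x,y)&=\Phi\big(|x-y|^2,\,4x_ny_n\big),\label{eq:G}\\
G_B(x,y)&=\Phi\big(|x-y|^2,\,R^{-2}(R^2-|x-z|^2)(R^2-|y-z|^2)\big).\label{eq:GB}
\end{align}
For integer $s$ this is Boggio's formula \cite{Boggio,GGS} after a change of variables. For $0<s<1$ see \cite{BGR,Bucur}, and for the half space and general $s$ see \cite{ADFJS}. We also put
\[
F(x,y):=\Phi(|x-y|^2,\infty).
\]
This is the Riesz kernel if $n>2s$, and it is identically $+\infty$ if $n\le2s$.

The integral operators with kernels $G$, $G_B$, $F$ on $\HH$, $B$, $\R^n$ are denoted by $\GG$, $\GG_B$, $\FF$. They act on measurable functions with values in $[0,\infty]$, with the conventions $0\cdot\infty=0$ and $f(\infty)=\infty$.

Assumption \eqref{eq:F} implies that $f$ is increasing, that $f(0)=f'(0)=0$, and that $f(t)\ge f(1)t^p$ for $t\ge1$. For $0<\alpha\le\beta$ it gives $f(\beta)\ge(\beta/\alpha)^pf(\alpha)$. Hence, by Bernoulli's inequality,
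\begin{equation}\label{eq:bern}
f(\beta)-f(\alpha)\ge p\,\frac{f(\alpha)}{\alpha}\,(\beta-\alpha).
\end{equation}

\begin{lemma}[Estimate from below]\label{lem:below}
Let $n>2s$. The regular part $K:=F-G$ extends to a positive continuous function on $\HH\times\HH$. With $c_0:=(2^s-1)17^{-n/2}$ one has, for $0<\delta\le1$,
\[
K(x,y)\ge c_0\,\delta^n\,G(x,y)\quad\text{whenever}\quad|x-y|\ge\delta x_n .
\]
\end{lemma}

\begin{proof}
Put $a=|x-y|^2$ and $b=4x_ny_n$. Then $K=k\int_b^\infty\tau^{s-1}(a+\tau)^{-n/2}d\tau$, which shows the first claim. If $|x-y|\ge\delta x_n$, then $y_n\le x_n+|x-y|\le2|x-y|/\delta$. Hence $b\le8a/\delta^2$ and $a+2b\le17a/\delta^2$. Integrating over $(b,2b)$ only, we obtain
\[
K(x,y)\ge\frac{k\,(2^s-1)\,b^s}{s\,(a+2b)^{n/2}}\ge c_0\delta^n\,\frac{k\,b^s}{s\,a^{n/2}}\ge c_0\delta^n\,G(x,y).\qedhere
\]
\end{proof}

For $\lambda>0$ we define $g_\lambda(z):=\Phi(|z|^2,16\lambda^2)$ if $|z_n|<\lambda$, and $g_\lambda(z):=0$ otherwise. This function increases with $\lambda$. Integrating first in $z'$, we find
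\[
\int_{\R^n}g_1\,dz=C\int_0^{16}\tau^{s-1}\int_{-1}^1\frac{dt}{\sqrt{t^2+\tau}}\,d\tau<\infty .
\]
By scaling it follows that
\begin{equation}\label{eq:g}
\int_{\R^n}g_\lambda\,dz=C\lambda^{2s}.
\end{equation}

\begin{lemma}\label{lem:cont}
Let $\psi\ge0$ be measurable and locally bounded in $\HH$, and let $U=\GG\psi$ be finite almost everywhere. Then $U$ is finite and continuous in $\HH$. If $U$ and $\psi$ are bounded on strips, then $U$ is uniformly continuous on each slab $\{\delta\le x_n\le L\}$ with $\delta>0$.
\end{lemma}

\begin{proof}
Let $0<r\le\min\{1/2,x_n/4\}$ and $|\tilde x-x|\le r^2$. Then $\tilde x_n\le(1+r)x_n$. For $|x-y|\ge r$ we also have $|\tilde x-y|\ge(1-r)|x-y|$. The substitution $\tau=(1+r)\sigma$ shows that
\[
\Phi\big((1-r)^2a,(1+r)b\big)\le(1+r)^s(1-r)^{-n}\,\Phi(a,b).
\]
For $|x-y|<r$ we have $G(\tilde x,y)\le g_{x_n}(\tilde x-y)$. Altogether
\[
U(\tilde x)\le\frac{(1+r)^s}{(1-r)^n}\,U(x)+\sup_{B_r(x)}\psi\int_{B_{2r}(0)}g_{x_n}\,dz .
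\]
So $U$ is locally bounded. The last integral tends to $0$ as $r\to0$, uniformly for bounded $x_n$. Both continuity statements follow by exchanging the roles of $x$ and $\tilde x$.
\end{proof}

We write $x^\lambda:=(x',2\lambda-x_n)$ and define, for $x\ne y$ in $\Sigma_\lambda$,
\[
P_\lambda(x,y):=G(x^\lambda,y^\lambda)-G(x,y^\lambda),\qquad Q_\lambda(x,y):=G(x,y)-G(x^\lambda,y).
\]
Inequalities of the following kind are due to Berchio, Gazzola and Weth \cite{BGW}; see also \cite{FC,FW}. We include the short proof, which covers all $s>0$.

\begin{lemma}\label{lem:refl}
For $x\neq y$ in $\Sigma_\lambda$ one has $0<P_\lambda(x,y)\le g_\lambda(x-y)$ and $P_\lambda(x,y)>Q_\lambda(x,y)$. For $x\in\Sigma_\lambda$ and $y_n\ge2\lambda$ one has $G(x^\lambda,y)\ge G(x,y)$.
\end{lemma}

\begin{proof}
Let $\bar x_n=2\lambda-x_n>x_n$ and $\bar y_n=2\lambda-y_n>y_n$. Put $a=|x-y|^2$ and $a'=|x-y^\lambda|^2=|x^\lambda-y|^2$, so that $a'>a$. Then
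\[
P_\lambda=\Phi(a,4\bar x_n\bar y_n)-\Phi(a',4x_n\bar y_n),
\]
which gives the first claim. Moreover,
\[
\frac{P_\lambda-Q_\lambda}{k}=\int_{4x_ny_n}^{4\bar x_n\bar y_n}\frac{\tau^{s-1}\,d\tau}{(a+\tau)^{n/2}}-\int_{4\bar x_ny_n}^{4x_n\bar y_n}\frac{\tau^{s-1}\,d\tau}{(a'+\tau)^{n/2}} .
\]
This is positive, since both limits of the second integral lie strictly between those of the first. The last claim follows from $|x^\lambda-y|\le|x-y|$ and $\bar x_n>x_n$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $u\in C(\HH)$ be nonnegative. Assume that for all large $t$,
\begin{equation}\label{eq:local}
u(x)\ge\int_{B_1(te_n)}\Phi(|x-y|^2,1)\,f(u(y))\,dy\quad\text{for all }x\in\overline{B_1(te_n)}.
\end{equation}
Then $\min_{\overline{B_1(te_n)}}u\le C$ for all large $t$. If $u$ is also monotone, then
\begin{equation}\label{eq:v}
v(x):=\lim_{t\to\infty}u(x+te_n),\qquad x\in\R^n,
\end{equation}
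is finite at some point.
\end{lemma}

\begin{proof}
The minimum $\mu$ satisfies $\mu\ge\Phi(4,1)\,|B_1|\,f(\mu)$. Since $f(\mu)\ge f(1)\mu^p$ for $\mu\ge1$, this bounds $\mu$. If $u$ is monotone, the nonempty compact sets $\{x\in\overline{B_1(0)}:u(x+te_n)\le C\}$ decrease as $t$ grows. Hence they have a common point.
\end{proof}

By \eqref{eq:G} and \eqref{eq:GB}, condition \eqref{eq:local} holds if $u\ge\GG f(u)$ in $\HH$. It also holds if $u\ge\GG_Bf(u)$ in $B=B_2(te_n)$ for all large $t$.

\section{Proof of the main estimate}\label{sect:gap}

\begin{proposition}\label{prop:gap}
There is $\kappa=\kappa(n,s,p)>0$ such that the following holds. Let $u\in C(\HH)$ be nonnegative, let $v:\R^n\to[0,\infty]$ be measurable, and assume that, pointwise,
\[
u\le\GG f(u)\ \text{ in }\HH,\qquad v\ge\FF f(v)\ \text{ in }\R^n,\qquad u\le v\ \text{ in }\HH .
\]
Then $(1+\kappa)\,u\le v$ in $\HH$.
\end{proposition}

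\begin{proof}
We may assume that $u\not\equiv0$. If $n\le2s$, then $v\equiv\infty$ and there is nothing to prove. So let $n>2s$. Put $h:=v-u$, and put $q:=f(u)/u$ where $u>0$ and $q:=0$ elsewhere.

If $x\in\HH$ and $v(x)<\infty$, then $\GG f(u)(x)\le\FF f(v)(x)<\infty$. Hence
\[
h(x)\ge\int_\HH K(x,y)f(v(y))\,dy+\int_\HH G(x,y)\big(f(v(y))-f(u(y))\big)\,dy .
\]
With \eqref{eq:bern} this yields
\begin{equation}\label{eq:h}
h(x)\ge\int_\HH K(x,y)f(u(y))\,dy+p\int_\HH G(x,y)\,q(y)\,h(y)\,dy .
\end{equation}
This inequality is trivially true where $v(x)=\infty$. Both terms on the right are nonnegative. By Lemma~\ref{lem:below} the first one has a positive lower bound on each compact subset of $\HH$.

We fix $z\in\HH$ and define
\[
B:=B_{z_n/2}(z),\qquad\rho(x):=1-\frac{2|x-z|}{z_n},\qquad M:=\sup_{x\in B}\ \rho(x)^n\,\frac{u(x)}{h(x)} .
\]
Since $\overline B$ is a compact subset of $\HH$, the number $M$ is finite. We shall bound it by a constant depending only on $n,s,p$, and we may assume $M>0$. Choose $\varepsilon\in(0,1)$ with $(1-\varepsilon)^{-n}=\sqrt p$. Let $x\in B$ with $h(x)<\infty$, and let $N\subset B$ be the open ball with centre $x$ and radius $\varepsilon\rho(x)z_n/2$. We split the integral $\GG f(u)(x)$ into two parts.

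\smallskip\noindent
\emph{First part: $y\in\HH\setminus N$.} Since $x_n\le3z_n/2$, we have $|x-y|\ge\delta x_n$ with $\delta=\varepsilon\rho(x)/3$. Lemma~\ref{lem:below} and the first term in \eqref{eq:h} give
\[
\int_{\HH\setminus N}G(x,y)f(u(y))\,dy\le\frac1{c_0}\Big(\frac3\varepsilon\Big)^n\frac{h(x)}{\rho(x)^n}.
\]

\smallskip\noindent
\emph{Second part: $y\in N$.} Here $\rho(y)\ge(1-\varepsilon)\rho(x)$, so that
\[
f(u(y))=q(y)u(y)\le\sqrt p\;M\rho(x)^{-n}\,q(y)h(y).
\]
The second term in \eqref{eq:h} gives
\[
\int_NG(x,y)f(u(y))\,dy\le\frac M{\sqrt p}\,\frac{h(x)}{\rho(x)^n}.
\]

\smallskip
We add both estimates, use $u\le\GG f(u)$, and take the supremum over $x$. Points with $h(x)=\infty$ do not contribute to $M$. The result is
\[
M\le\frac1{c_0}\Big(\frac3\varepsilon\Big)^n+\frac M{\sqrt p}.
\]
Hence $M\le1/\kappa$ with $\kappa:=c_0(\varepsilon/3)^n(1-p^{-1/2})$. Since $\rho(z)=1$, we conclude that $\kappa u(z)\le h(z)$.
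\end{proof}

\begin{corollary}\label{cor:mono}
Let $u\in C(\HH)$ be nonnegative and monotone with $u\le\GG f(u)$. Assume that the limit $v$ in \eqref{eq:v} satisfies $v\ge\FF f(v)$ and is finite at some point. Then $u\equiv0$.
\end{corollary}

\begin{proof}
If $u\not\equiv0$, then $v\ge\FF f(v)>0$ everywhere. Choose $x$ with $v(x)<\infty$. For large $t$, Proposition~\ref{prop:gap} gives
\[
(1+\kappa)\,u(x+te_n)\le v(x+te_n)=v(x).
\]
Letting $t\to\infty$ yields $(1+\kappa)v(x)\le v(x)$, a contradiction.
\end{proof}

\section{Auxiliary results for solutions in the half space}\label{sect:aux}

We first show that boundedness on strips implies monotonicity. The proof combines moving planes in integral form, as in \cite{BGW,CLO,FW}, with compactness under translations, as in \cite{Dancer}.

\begin{lemma}[Monotonicity]\label{lem:planes}
Let $s>0$ and let $u\in C(\HH)$ be nonnegative and bounded on strips with $u=\GG f(u)$. Then $u$ is monotone.
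\end{lemma}

\begin{proof}
Put $w_\lambda(x):=u(x^\lambda)-u(x)$ for $x\in\Sigma_\lambda$. We have to show that $w_\lambda\ge0$ for all $\lambda>0$. We split $\HH$ into $\Sigma_\lambda$, its reflection and $\{y_n\ge2\lambda\}$. By Lemma~\ref{lem:refl} the last region contributes a nonnegative amount to $w_\lambda$, so that
\begin{equation}\label{eq:w}
\begin{split}
w_\lambda(x)\ge{}&\int_{\Sigma_\lambda}P_\lambda(x,y)\big(f(u(y^\lambda))-f(u(y))\big)\,dy\\
&+\int_{\Sigma_\lambda}(P_\lambda-Q_\lambda)(x,y)\,f(u(y))\,dy .
\end{split}
\end{equation}
All integrals converge absolutely, because $u(x)$ and $u(x^\lambda)$ are finite and $f(u)$ is bounded on $\Sigma_{2\lambda}$.

Define $c_\lambda(y):=\max_{[0,u(y)]}f'$ if $y\in\Sigma_\lambda$ and $w_\lambda(y)<0$, and $c_\lambda(y):=0$ for all other $y\in\R^n$. These functions are uniformly bounded for bounded $\lambda$. By \eqref{eq:w} and Lemma~\ref{lem:refl}, the negative part $w_\lambda^-:=\max\{-w_\lambda,0\}$ satisfies
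\[
w_\lambda^-(x)\le\int_{\Sigma_\lambda}g_\lambda(x-y)\,c_\lambda(y)\,w_\lambda^-(y)\,dy .
\]
The function $w_\lambda^-\le u$ is bounded. So if $w_\lambda^-\not\equiv0$, there is $x\in\Sigma_\lambda$ with
\begin{equation}\label{eq:half}
\int_{\R^n}g_\lambda(x-y)\,c_\lambda(y)\,dy\ge\frac12 .
\end{equation}
In view of \eqref{eq:g}, this is impossible for small $\lambda$.

Suppose now that $\mu:=\inf\{\lambda>0:w_\lambda^-\not\equiv0\}$ is finite. Then $\mu>0$, and $w_\mu\ge0$ by continuity. There are $\lambda_j\in(\mu,2\mu)$ with $\lambda_j\to\mu$, and points $x^j\in\Sigma_{\lambda_j}$, for which \eqref{eq:half} holds. We consider the solutions
\[
u_j(y):=u\big(y+((x^j)',0)\big)
\]
and denote by $\tilde c_j$ the corresponding translates of $c_{\lambda_j}$. By Lemma~\ref{lem:cont} we may pass to a subsequence such that $u_j\to u_\infty$ locally uniformly in $\HH$ and such that $x^j_n$ converges.

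We claim that $\tilde c_j(y)\to0$ for every $y\in\Sigma_\mu$. If $u_\infty(y)=0$, this follows from $f'(0)=0$. If $u_\infty(y)>0$, we apply \eqref{eq:w} to $u_j$ with $\lambda=\mu$. The first integral there is nonnegative, so Fatou's lemma gives
\[
u_\infty(y^\mu)-u_\infty(y)\ge\int_{\Sigma_\mu}(P_\mu-Q_\mu)(y,z)\,f(u_\infty(z))\,dz>0 .
\]
Hence $u_j(y^{\lambda_j})>u_j(y)$ and $\tilde c_j(y)=0$ for large $j$. This proves the claim.

The functions $\tilde c_j$ are thus uniformly bounded and tend to $0$ almost everywhere in $\R^n$. The functions $g_{2\mu}(x^j_ne_n-\cdot)$ converge in $L^1(\R^n)$. Therefore
\[
\int_{\R^n} g_{2\mu}(x_n^je_n-y)\,\tilde c_j(y)\,dy\to0,
\]
which contradicts \eqref{eq:half}.
\end{proof}

The next two lemmas identify solutions of the differential equations with Green potentials. For bounded solutions, representations of this type are found in \cite{RW1,RW2,FW}; see also \cite{FC,CFY}. As in the uniqueness lemma of \cite{GRS}, the point is to exclude solutions of the homogeneous problem by their growth. Here the growth bound comes from the equation.

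\begin{lemma}[Integer order]\label{lem:reppoly}
Let $u$ be as in Theorem~\ref{thm:poly} and let $s=m$. Then $u\ge0$ and $u=\GG f(u)$ in $\HH$.
\end{lemma}

\begin{proof}
We fix $\eta\in C_c^\infty(B_2(0))$, radial and nonincreasing, with $0\le\eta\le1$ and $\eta=1$ on $B_1(0)$. We also fix an integer $\ell\ge2mp/(p-1)$. For $z_n\ge2$ we test \eqref{eq:poly} with $\eta_z^\ell$, where $\eta_z:=\eta(\cdot-z)$. Since $(\ell-2m)p\ge\ell$, H\"older's inequality gives
\[
\int f(|u|)\,\eta_z^\ell\,dx\le C\int_{B_2(z)}|u|\,\eta_z^{\ell-2m}\,dx\le C\Big(\int|u|^p\eta_z^\ell\,dx\Big)^{1/p}.
\]
As $|u|^p\le1+f(|u|)/f(1)$, it follows that $\int_{B_1(z)}|u|\,dx\le C$ uniformly in $z$. In $\Sigma_2$ the function $u$ is either bounded or, being monotone, satisfies $0\le u(x)\le u(x+2e_n)$. In both cases
\begin{equation}\label{eq:growth}
\int_{\HH\cap B_R(0)}|u|\,dx\le CR^n\qquad\text{for all }R\ge1 .
\end{equation}

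Let $0\le\psi\in C_c^\infty(\HH)$ and $\phi:=\GG\psi$, so that $(-\Delta)^m\phi=\psi$ in $\HH$. We may write
\[
G(x,y)=k\,(4x_ny_n)^m\int_0^1\sigma^{m-1}\big(|x-y|^2+4x_ny_n\sigma\big)^{-n/2}\,d\sigma .
\]
This shows that $\phi$ is smooth up to $\partial\HH$ and satisfies the Dirichlet conditions. It also shows that $|\nabla^j\phi(x)|\le C_j|x|^{m-n-j}$ for large $|x|$.

We test \eqref{eq:poly} with $\phi\,\eta(\cdot/R)$. No boundary terms occur, since both functions satisfy the Dirichlet conditions. For large $R$ we obtain, using \eqref{eq:growth},
\begin{align*}
\int_\HH f(|u|)\,\phi\,\eta(\cdot/R)\,dx&=\int_\HH u\psi\,dx+O\Big(R^{-m-n}\int_{\HH\cap B_{2R}(0)}|u|\,dx\Big)\\
&=\int_\HH u\psi\,dx+O(R^{-m}).
\end{align*}
Monotone convergence and the symmetry of $G$ yield $\int_\HH\psi\,\GG f(|u|)\,dx=\int_\HH u\psi\,dx$. So $u=\GG f(|u|)$ almost everywhere, and by Lemma~\ref{lem:cont} everywhere. In particular $u\ge0$.
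\end{proof}

\begin{lemma}[Fractional order]\label{lem:repfrac}
Let $u$ be as in Theorem~\ref{thm:frac}. Then $u=\GG f(u)$ in $\HH$.
\end{lemma}

\begin{proof}
The balls $B^R:=B_R(Re_n)=\{|x|^2<2Rx_n\}$ increase to $\HH$ as $R\to\infty$. We use the standard representation in a ball, see \cite{BGR,Bucur}; the uniqueness of continuous distributional solutions follows from the maximum principle in \cite{Silvestre}. It states that $u=\GG_{B^R}f(u)+H_R$ in $B^R$, where
\begin{gather*}
H_R(x)=\int_{\R^n\setminus B^R}\Pi_R(x,y)\,u(y)\,dy,\\
\Pi_R(x,y)=c_{n,s}\Big(\frac{2Rx_n-|x|^2}{|y|^2-2Ry_n}\Big)^s\frac1{|x-y|^n},
\end{gather*}
and where $\Pi_R(x,\cdot)$ has integral $1$. By \eqref{eq:GB} the kernels $G_{B^R}$ increase to $G$. Hence $H_R\to H:=u-\GG f(u)\ge0$ pointwise.

Fix $x,\tilde x\in\HH$ and $L>|x|+|\tilde x|$. If $y\notin B^R$ and $|y|\le L$, then $y_n\le L^2/(2R)$. Since $u$ is continuous and vanishes outside $\HH$, the contribution of these $y$ to $H_R(\tilde x)$ tends to $0$. For $|y|>L$ we have
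\[
\frac{\Pi_R(\tilde x,y)}{\Pi_R(x,y)}\le\Big(\frac{2R\tilde x_n-|\tilde x|^2}{2Rx_n-|x|^2}\Big)^s\Big(\frac{L+|x|}{L-|\tilde x|}\Big)^n .
\]
Letting first $R\to\infty$ and then $L\to\infty$, we get $H(\tilde x)\le(\tilde x_n/x_n)^sH(x)$. So $H=c\,x_n^s$ with a constant $c\ge0$. We now have $u\ge\GG f(u)$ and $u\ge c\,x_n^s$, and Lemma~\ref{lem:finite} forces $c=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:poly} and \ref{thm:frac}}

By Lemmas \ref{lem:reppoly} and \ref{lem:repfrac}, both theorems are contained in the following one.

\begin{theorem}\label{thm:int}
Let $s>0$ and $n\ge1$. Let $u\in C(\HH)$ be nonnegative with $u=\GG f(u)$ in $\HH$. If $u$ is bounded on strips or monotone, then $u\equiv0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:planes}, $u$ is monotone in either case. Let $v$ be the limit in \eqref{eq:v}. By Lemma~\ref{lem:finite} it is finite at some point. For $x\in\R^n$ and $t>-x_n$ we have
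\[
u(x+te_n)=\int_{\{y_n>-t\}}\Phi\big(|x-y|^2,\,4(x_n+t)(y_n+t)\big)\,f(u(y+te_n))\,dy .
\]
Both the integrand and the domain of integration increase with $t$. Monotone convergence gives $v=\FF f(v)$, and Corollary~\ref{cor:mono} yields $u\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{thm:epi}}

Here $s=1$. After a translation we may assume that $\varphi\ge0$. We extend $u$ by $0$ to a continuous function on $\R^n$.

\smallskip\noindent
\emph{Case I: $u$ is monotone.} We verify the assumptions of Corollary~\ref{cor:mono}. Let $B$ be any ball. For large $t$ we have $\overline B+te_n\subset\Omega$. The maximum principle then gives
\[
u(\cdot+te_n)\ge\GG_Bf(u(\cdot+te_n))\quad\text{in }B .
\]
Taking $B=B_2(0)$, we see from Lemma~\ref{lem:finite} that $v(x_0)<\infty$ for some $x_0$. Taking $B=B_R(0)$ and letting first $t\to\infty$ and then $R\to\infty$, we obtain $v\ge\FF f(v)$. In the same way, the mean value inequality for the superharmonic functions $u(\cdot+te_n)$ gives
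\begin{equation}\label{eq:mean}
\frac1{|B_R|}\int_{B_R(x_0)}v\,dx\le v(x_0)\qquad\text{for all }R>0 .
\end{equation}

It remains to show that $u\le U:=\GG f(u)$. We have $U\le\FF f(v)\le v$, and $v$ is finite almost everywhere by \eqref{eq:mean}. By Lemma~\ref{lem:cont}, $U$ is continuous in $\HH$, and so $u-U$ is harmonic in $\Omega$. Let $\zeta:=\max\{u-U,0\}$ in $\HH$ and $\zeta:=0$ elsewhere. Since $0\le\zeta\le u$, this function is continuous on $\R^n$. It is harmonic in the open set $\{\zeta>0\}\subset\Omega$, and hence subharmonic in $\R^n$.

Thus $\zeta(x)$ is at most the mean of $\zeta$ over $B_R(x)$, for every $R$. Letting $R\to\infty$ and using $\zeta\le v$ and \eqref{eq:mean}, we first get $\zeta\le v(x_0)$. Since $\zeta$ vanishes on a half space, the same limit now gives $\zeta(x)\le\frac12\sup\zeta$ for all $x$. So $\zeta\equiv0$, that is, $u\le U$. Corollary~\ref{cor:mono} shows that $u\equiv0$.

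\smallskip\noindent
\emph{Case II: $\varphi(x')\to\infty$ as $|x'|\to\infty$.} In this case monotonicity is classical \cite{EL}. We recall the argument of Berestycki and Nirenberg \cite{BN}, which needs no regularity of $\partial\Omega$.

Suppose that $u\not\equiv0$, so that $u>0$ in $\Omega$. The caps $D_\lambda:=\Omega\cap\{x_n<\lambda\}$ are bounded, and their reflections lie in $\Omega$. In $D_\lambda$ the function $w_\lambda(x)=u(x^\lambda)-u(x)$ solves an equation $-\Delta w_\lambda=c\,w_\lambda$, where $c$ is bounded uniformly for bounded $\lambda$. It is nonnegative on $\partial D_\lambda$, and it is positive on a part of the boundary of each component of $D_\lambda$.

The maximum principle for sets of small measure gives $w_\lambda\ge0$ for $\lambda$ close to $\min\varphi$. If $w_\mu\ge0$, then $w_\mu>0$ in $D_\mu$ by the strong maximum principle. For $\lambda$ close to $\mu$ we therefore have $w_\lambda>0$ on a compact set whose complement in $D_\lambda$ has small measure. The maximum principle in that complement gives $w_\lambda\ge0$. So $w_\lambda\ge0$ for all $\lambda$, and $u$ is monotone. Case~I now gives a contradiction. \hfill$\square$

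\section{Proof of Theorem \ref{thm:dom}}

We rescale at the boundary as in \cite{GRS,RW1}. If the claim fails, there are solutions $u_j$ with $M_j:=\|u_j\|_\infty\to\infty$ and points $x_j\in\Omega$ such that
\[
|u_j(x_j)|>\varepsilon M_j,\qquad d(x_j)\le L\mu_j,\qquad\text{where }\mu_j:=M_j^{-\frac{p-1}{2m}}\to0 .
\]
Let $\tilde x_j\in\partial\Omega$ be a point nearest to $x_j$. Let $O_j$ be an orthogonal matrix that maps $e_n$ to the interior unit normal at $\tilde x_j$. We define
\[
U_j(\xi):=M_j^{-1}u_j(\tilde x_j+\mu_jO_j\xi)\qquad\text{for }\xi\in\Omega_j:=\mu_j^{-1}O_j^{-1}(\Omega-\tilde x_j).
\]
These functions solve $(-\Delta)^mU_j=|U_j|^p$ in $\Omega_j$ under Dirichlet conditions, and $|U_j|\le1$. Moreover $|U_j(\xi_j)|>\varepsilon$ at the points $\xi_j:=\mu_j^{-1}d(x_j)e_n$, which form a bounded sequence.

The domains $\Omega_j$ converge to $\HH$ locally in the $C^{2m,\gamma}$-sense. The local $L^q$ and Schauder estimates of Agmon, Douglis and Nirenberg \cite{ADN} therefore bound $U_j$ in $C^{2m,\gamma}(\overline{\Omega_j}\cap B_R(0))$, uniformly in $j$, for each $R$. After flattening the boundary, a subsequence converges in $C^{2m}_{\rm loc}(\overline\HH)$. The limit $U$ is a bounded solution of \eqref{eq:poly} with $f(t)=t^p$, and $\sup|U|\ge\varepsilon$. This contradicts Theorem~\ref{thm:poly}. \hfill$\square$

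\begin{thebibliography}{99}

\bibitem{ADFJS} N. Abatangelo, S. Dipierro, M. M. Fall, S. Jarohs, A. Salda\~na, Positive powers of the Laplacian in the half-space under Dirichlet boundary conditions, Discrete Contin. Dyn. Syst. 39 (2019), 1205--1235.

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, Comm. Pure Appl. Math. 12 (1959), 623--727.

\bibitem{BDGQ} B. Barrios, L. Del Pezzo, J. Garc\'ia-Meli\'an, A. Quaas, Monotonicity of solutions for some nonlocal elliptic problems in half-spaces, Calc. Var. Partial Differential Equations 56 (2017), Art. 39.

\bibitem{BGW} E. Berchio, F. Gazzola, T. Weth, Radial symmetry of positive solutions to nonlinear polyharmonic Dirichlet problems, J. Reine Angew. Math. 620 (2008), 165--183.

\bibitem{BN} H. Berestycki, L. Nirenberg, On the method of moving planes and the sliding method, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

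\bibitem{BGR} R. M. Blumenthal, R. K. Getoor, D. B. Ray, On the distribution of first hits for the symmetric stable processes, Trans. Amer. Math. Soc. 99 (1961), 540--554.

\bibitem{Boggio} T. Boggio, Sulle funzioni di Green d'ordine $m$, Rend. Circ. Mat. Palermo 20 (1905), 97--135.

\bibitem{Bucur} C. Bucur, Some observations on the Green function for the ball in the fractional Laplace framework, Commun. Pure Appl. Anal. 15 (2016), 657--699.

\bibitem{CFY} W. Chen, Y. Fang, R. Yang, Liouville theorems involving the fractional Laplacian on a half space, Adv. Math. 274 (2015), 167--198.

\bibitem{CLO} W. Chen, C. Li, B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math. 59 (2006), 330--343.

\bibitem{CLZ} Z. Chen, C.-S. Lin, W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, J. Funct. Anal. 266 (2014), 1088--1105.

\bibitem{Dancer} E. N. Dancer, Some notes on the method of moving planes, Bull. Austral. Math. Soc. 46 (1992), 425--434.

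\bibitem{DFP} L. Dupaigne, A. Farina, T. Petitt, Liouville-type theorems for the Lane--Emden equation in the half-space and cones, J. Funct. Anal. 284 (2023).

\bibitem{DSS} L. Dupaigne, B. Sirakov, P. Souplet, A Liouville-type theorem for the Lane--Emden equation in a half-space, Int. Math. Res. Not. IMRN 2022, 9024--9043.

\bibitem{EL} M. J. Esteban, P.-L. Lions, Existence and non-existence results for semilinear elliptic problems in unbounded domains, Proc. Roy. Soc. Edinburgh Sect. A 93 (1982), 1--14.

\bibitem{FW} M. M. Fall, T. Weth, Monotonicity and nonexistence results for some fractional elliptic problems in the half-space, Commun. Contemp. Math. 18 (2016), 1550012.

\bibitem{FC} Y. Fang, W. Chen, A Liouville type theorem for poly-harmonic Dirichlet problems in a half space, Adv. Math. 229 (2012), 2835--2867.

\bibitem{Farina} A. Farina, On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$, J. Math. Pures Appl. 87 (2007), 537--561.

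\bibitem{GGS} F. Gazzola, H.-Ch. Grunau, G. Sweers, Polyharmonic Boundary Value Problems, Lecture Notes in Mathematics 1991, Springer, 2010.

\bibitem{GS} B. Gidas, J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{GRS} H.-Ch. Grunau, F. Robert, G. Sweers, Optimal estimates from below for biharmonic Green functions, Proc. Amer. Math. Soc. 139 (2011), 2151--2161.

\bibitem{Le} P. Le, The polyharmonic H\'enon--Lane--Emden conjecture, arXiv:2611.02448.

\bibitem{LS} Y. Li, P. Souplet, A Liouville theorem for the Lane--Emden system in the half-space, preprint, 2024.

\bibitem{QX} A. Quaas, A. Xia, Liouville type theorems for nonlinear elliptic equations and systems involving fractional Laplacian in the half space, Calc. Var. Partial Differential Equations 52 (2015), 641--659.

\bibitem{RW1} W. Reichel, T. Weth, A priori bounds and a Liouville theorem on a half-space for higher-order elliptic Dirichlet problems, Math. Z. 261 (2009), 805--827.

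\bibitem{RW2} W. Reichel, T. Weth, Existence of solutions to nonlinear, subcritical higher order elliptic Dirichlet problems, J. Differential Equations 248 (2010), 1866--1878.

\bibitem{Silvestre} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, Comm. Pure Appl. Math. 60 (2007), 67--112.

\bibitem{WXY} J. Wei, M. Xu, H. Yang, Liouville theorems for nonlinear polyharmonic equations with indefinite nonlinearities, arXiv:2611.20600.

\end{thebibliography}

\end{document}
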